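\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\RR}{\mathcal R}
\newcommand{\pa}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\dd}{\mathsf d}
\newcommand{\sss}{\mathsf s}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\tvp}{\tilde\varphi}
\newcommand{\err}{O(N^{-1/4+})}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

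\begin{document}

\title[Free energy expansion of planar Coulomb gases for $0<\beta\le 2$]{Free energy expansion of planar Coulomb gases for $0<\beta\le2$:\\ surface tension and the Zabrodin--Wiegmann prediction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the planar Coulomb gas at inverse temperature $0<\beta\le2$, in a smooth potential whose droplet is connected and has a smooth boundary and any number of holes. We prove the large-$N$ expansion of the free energy through the constant term. It contains a surface tension term of order $\sqrt N$, the topological term $\frac{6-\chi}{12}\log N$ predicted by Jancovici, Manificat and Pisani, and the constant term predicted by Zabrodin and Wiegmann. For $\beta<2$, only the terms down to order $N$ were known, even for the quadratic potential. We also compute the derivative of the surface tension at $\beta=2$, and find that it is not zero. The proof uses no determinantal structure. It combines an exponential screening estimate, valid up to the edge of the droplet, with Ward identities.
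\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model}
The planar Coulomb gas at inverse temperature $\beta>0$ in a potential $Q$ is the probability measure on $\C^N$ with normalising constant
\begin{equation}\label{ZN}
Z_N=\int_{\C^N}\prod_{j<k}|z_j-z_k|^\beta\prod_{j=1}^Ne^{-\frac\beta2NQ(z_j)}\,dA(z_j),\qquad dA=\frac{d^2z}\pi .
\end{equation}
For large $N$ the particles are distributed according to the probability measure $\sigma$ that minimises
\[
\iint\log\frac1{|z-w|}\,d\sigma(z)\,d\sigma(w)+\int Q\,d\sigma .
\]
We write $I_Q$ for the minimum. The support $S$ of $\sigma$ is called the droplet, and $d\sigma=\Delta Q\,1_S\,dA$ with $\Delta=\pa\bp$.

\subsection{Free energy expansion: predictions and earlier work}
Three predictions describe $\log Z_N$ beyond order $N$, for a connected droplet in the fluid phase.
\begin{itemize}
\item For $\beta\ne2$ there is a surface tension term of order $\sqrt N$. Can, Forrester, T\'ellez and Wiegmann \cite{CFTW} study it and report a conjecture of Lutsyshin on its value.
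\item The coefficient of $\log N$ is $(6-\chi)/12$ at every temperature, where $\chi$ is the Euler characteristic of $S$. This is due to Jancovici, Manificat and Pisani \cite{JMP}; see also \cite{TF}.
\item The constant term is an explicit functional of $S$ and $\Delta Q$, which contains the determinant of the Laplacian outside $S$. This is due to Zabrodin and Wiegmann \cite{ZW}, who worked at general $\beta$.
\end{itemize}

For general $\beta$, the expansion down to order $N$ was proved by Lebl\'e and Serfaty \cite{LS17}, with error bounds in \cite{BBNY,AS,Se}. The results beyond that order concern $\beta=2$, where $Z_N$ is a determinant. Radially symmetric potentials were treated in \cite{BKS,ACC}. Byun, Seo and Yang \cite{BSY} proved the expansion for $Q=|z|^2-2c\log|z-a|$ by deforming the potential to a radial one, and their paper is our starting point. Byun, Yang and Yoo \cite{BYY} extended it to anisotropic quadratic fields; see also \cite{Ro}. For gases confined to a curve all $\beta$ are understood \cite{CJ}. For a two-dimensional droplet and $\beta\neq2$, we know of no proof of any of the three predictions, even when $Q=|z|^2$.

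In this work we prove all three for $0<\beta\le2$ and general $Q$.

\subsection{Screening}
The restriction $\beta\le2$ comes from one fact. If $\mathcal V$ is the Vandermonde determinant, then $|\mathcal V|^\beta=|\mathcal V|^2e^{-(2-\beta)\log|\mathcal V|}$, and $(2-\beta)\log|\mathcal V|$ is plurisubharmonic. Berman \cite{Be} used this to prove deviation inequalities. Chafa\"i \cite{Ch} derived a Poincar\'e inequality for the Ginibre gas from H\"ormander's estimate \cite{Ho}. Boursier and Lebl\'e \cite{BL} combined H\"ormander's estimate with the Helffer--Sj\"ostrand formula \cite{HS} to prove decay of correlations and the existence of a fluid phase. We use the same combination. The version we need holds for general potentials and up to the edge, and we prove it in full.

Screening alone does not give the expansion, because correlations along the edge decay only like an inverse square. These correlations affect the coefficient of $\log N$. We compute their contribution in Section~\ref{S_edge}.

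\section{Main results}

Let $\check Q$ be the function $\int\log|z-w|^2d\sigma(w)$, shifted by the constant that makes it equal to $Q$ on $S$.

\begin{defi}[Regular potential]
A lower semicontinuous $Q:\C\to\mathbb R\cup\{+\infty\}$ with $\liminf_{z\to\infty}Q/\log|z|^2>1$ is \emph{regular} if the following hold.
\begin{itemize}
\item $S$ is the closure of a connected open set bounded by finitely many disjoint smooth Jordan curves $\Gamma_i$.
\item $Q$ is $C^\infty$ near $S$, and $\rho:=\Delta Q>0$ on $S$.
\item $Q>\check Q$ outside $S$.
\end{itemize}
\end{defi}

Put $u=\log\rho$ on $S$, and let $U$ be its continuous extension that is bounded and harmonic off $S$. Map each hole conformally onto the unit disc, and the unbounded component of $S^c$ onto the exterior disc with $\infty$ fixed. Call these maps $\psi$, and put $u_e=\log|\psi'|^2$ on $S^c$. We orient $\pa S$ positively, with tangent angle $\vartheta$ and outward normal derivative $\pa_n$. Define
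\[
L_i=\int_{\Gamma_i}\sqrt\rho\,|dz|,\qquad \kappa_i=\int_{\Gamma_i}\pa_nu\,|dz|,\qquad L=\sum_iL_i,\qquad\kappa=\sum_i\kappa_i,
\]
and
\begin{equation}\label{F}
\FF=\frac{(4-\beta)^2}{16\beta}\int_\C|\pa U|^2dA-\frac1{24}\Big(\int_S|\pa u|^2dA+\int_{S^c}|\pa u_e|^2dA+\frac1\pi\oint_{\pa S}(u-u_e)\,d\vartheta\Big).
\end{equation}

\begin{thm}[\textbf{Free energy expansion}]\label{Thm_main}
Let $0<\beta\le2$. There are constants $c_1,\dots,c_5$, depending only on $\beta$, such that for every regular $Q$ and every $\eps>0$,
\begin{equation}\label{main}
\begin{split}
\log Z_N&=-\frac\beta2I_QN^2+\frac\beta4N\log N+\Big(c_1-\Big(1-\frac\beta4\Big)\int u\,d\sigma\Big)N+c_2L\sqrt N\\
&\quad+\frac{6-\chi}{12}\log N+\FF+c_3\kappa+c_4+c_5\chi+O(N^{-1/4+\eps}).
\end{split}
\end{equation}
The error is uniform for $\beta$ in compact subsets of $(0,2]$.
\end{thm}

\begin{thm}[\textbf{Surface tension}]\label{Thm_tension}
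As $\beta\uparrow2$,
\[
c_2(\beta)=\frac{2-\beta}{3\pi^{3/2}}+O\big((2-\beta)^{7/6}\big).
\]
In particular the $\sqrt N$ term is present for all $\beta<2$ close to $2$.
\end{thm}

Lutsyshin's conjecture reads $c_2=-\frac2{3\pi^{3/2}}\log\frac\beta2$. Theorem~\ref{Thm_tension} confirms it to first order at $\beta=2$.

\begin{rem}[Comparison with the prediction]
For simply connected $S$, the sum $\FF+c_3\kappa$ is the functional in \cite[(4.8)--(4.9)]{ZW}. There $\beta$ stands for our $\beta/2$, and the undetermined constant $\mu$ is $4\pi c_3$. By the Polyakov--Alvarez formula, the part of \eqref{F} that involves $u_e$ is $-\frac12\log\det_\zeta\Delta_{\C\setminus S}$, in the normalisation of \cite{ZW,BSY}. The coefficient of $\int_S|\pa u|^2$ agrees with the anomaly predicted for Laughlin states \cite{CLW,FK}. At $\beta=2$, comparison with the radial formulas of \cite{BKS} gives
\[
c_1=\tfrac12\log(2\pi)-1,\quad c_2=0,\quad c_3=-\tfrac1{32\pi},\quad c_4=\tfrac12\log(2\pi),\quad c_5=\zeta'(-1).
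\]
\end{rem}

\begin{rem}[Point charge insertion]
If $\Delta Q=1$ on $S$, then $u=0$ and $\FF$ does not depend on $\beta$. The potential $|z|^2-2c\log|z-a|$ is of this type, and it is regular away from its critical value \cite{BBLM}. So the two constant terms found in \cite{BSY}, for instance $\frac1{12}\log\frac c{1+c}$ in the doubly connected phase, are the same for all $0<\beta\le2$, up to $c_4+c_5\chi$.
\end{rem}

\begin{rem}[Scope]
We do not evaluate $c_1,\dots,c_5$ for $\beta<2$. The proof expresses $c_2$ and $c_3$ through the second and third moments of the density at the edge. We do not treat $\beta>2$, or droplets that are singular or disconnected. We do not expect the exponent $1/4$ to be optimal.
\end{rem}

\subsection*{Organisation of the paper}
Section~\ref{S_proof} deduces Theorem~\ref{Thm_main} from three propositions. They are proved in Section~\ref{S_screen} (screening), Section~\ref{S_ward} (Ward identities) and Section~\ref{S_edge} (the edge), and these sections do not use the deduction. Section~\ref{S_tension} proves Theorem~\ref{Thm_tension}.

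\section{Proof of Theorem~\ref{Thm_main}}\label{S_proof}

As in \cite{BSY}, we differentiate the free energy along a deformation. For $\beta<2$ there is no solvable reference model, so the dependence on $N$ must be found as well. We subtract the explicit terms and study the remainder in three steps.
\begin{itemize}
\item At fixed $N$, the remainder depends only on the numbers $L_i,\kappa_i$ (Proposition~\ref{P_deform}).
\item For simply connected droplets, this dependence is affine (Proposition~\ref{P_disc}).
\item Adding a particle or opening a hole has a local cost (Proposition~\ref{P_defect}). This gives the dependence on $N$ and $\chi$.
\end{itemize}

\subsection{Conventions}
Put
\[
b=\beta/2,\qquad\alpha=1/b-1/2,\qquad\vp=bNQ .
\]
We write $Z_N[\vp]$ when the potential varies. Let $X[f]=\sum_jf(z_j)$ and $\Fl[f]=X[f]-N\int f\,d\sigma$. The density $n$ is defined by $\E X[f]=\int fn\,dA$. Covariances are bilinear.

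Fix a small $\eps>0$. The symbol $N^{a+}$ stands for $CN^{a+C'\eps}$ with an absolute constant $C'$. We write $A\simeq B$ if $A-B=O(N^{-10})$. An event holds \emph{w.o.p.} if its probability is $1-O(N^{-\infty})$. All estimates are uniform over smooth compact families of data, and for $b$ in compact subsets of $(0,1]$. We use the lengths
\[
\ell_0=N^{-1/2+\eps},\qquad r=N^{-1/2+3\eps},\qquad\ell=N^{-1/2+4\eps},\qquad\delta=N^{-100}.
\]
Let $\dd$ be the signed distance to $\pa S$, positive outside $S$. A \emph{bulk point} has $\dd\le-c\ell$, for any fixed $c>0$. A \emph{layer function} is supported in $|\dd|\le C\ell$. A \emph{layer cutoff} is a smooth compactly supported function of $\dd/\ell$ that equals $1$ on $|\dd|\le\ell$.

Let $\eta_1$ be a smooth radial probability density for $dA$, supported in the unit disc and constant near $0$. Put $\eta_R=R^{-2}\eta_1(\cdot/R)$ and $h_R=\eta_R*\log|\cdot|^2$. For radial functions we use the variable $x=\log|z|^2$, and a prime denotes $d/dx$.

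A \emph{background} is a pair $(S,\rho)$, with $S$ as in the definition above and $\rho$ a smooth positive probability density on $S$. Normalise $\check Q=\log|\cdot|^2*\sigma$. Just outside $S$, any smooth extension of $\check Q|_S$ exceeds $\check Q$ by an amount comparable to $\dd^2$. So every background comes from a smooth regular potential of quadratic growth. Up to a constant, two potentials with the same background agree to infinite order on $\pa S$. By Lemma~\ref{L_apriori} their partition functions then agree up to a factor $1+O(N^{-\infty})$. We may therefore use whichever is convenient.

Write $\varrho=N\rho$ and $I[\varrho]=N^2I_Q=\iint\log|z-w|\,\varrho(z)\varrho(w)\,dA\,dA$. Define
\[
\EE[\varrho]=-b\alpha\int\varrho\log\varrho\,dA+\FF-\frac\chi{12}\log N,\qquad
\RR[\varrho]=\log\frac{Z_N}{N!}+bI[\varrho]-\EE[\varrho].
\]
Since $\oint d\vartheta=2\pi\chi$, the expression $\FF-\frac\chi{12}\log N$ is \eqref{F} with $\log\varrho$ in place of $u$. The first coefficient in \eqref{F} equals $b\alpha^2/2$. Along a smooth family of backgrounds at fixed $N$, we have $\dot I_Q=\int\dot Q\,d\sigma$, and hence
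\begin{equation}\label{Rdot}
\dot\RR=-bN\,\E\Fl[\dot Q]-\dot\EE .
\end{equation}
By Stirling's formula, Theorem~\ref{Thm_main} is equivalent to
\begin{equation}\label{goal}
\RR=\mu N+c_2L\sqrt N+c_3\kappa+e+(1-\chi)e'+\err
\end{equation}
for some constants $\mu,c_2,c_3,e,e'$.

\subsection{Three ingredients}

\begin{prop}[\textbf{Deformations}]\label{P_deform}\leavevmode
\begin{itemize}
\item[(i)] Two backgrounds with the same list of pairs $(L_i,\kappa_i)$, outer curve first, have the same $\RR$ up to $\err$.
\item[(ii)] If $S$ is fixed and $\dot\rho$ is supported in its interior, then $\dot\RR=\err$.
\item[(iii)] If $u$ is harmonic in a fixed disc or a fixed one-sided neighbourhood of $\Gamma_i$ in $S$, then $n=N\rho+O(N^{-5/4+})$ at the bulk points of any smaller such set.
\item[(iv)] If the background and $f$ are radial, then $\E\Fl[f]=\alpha\int_S(f''-f'u')\,dx+\err$.
\end{itemize}
\end{prop}

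\begin{prop}[\textbf{Simply connected droplets at fixed $N$}]\label{P_disc}
There are numbers $A_N,s_N,k_N$ such that, for all simply connected backgrounds,
\[
\RR=A_N+s_NL\sqrt N+k_N\kappa+\err .
\]
\end{prop}

To compare different $N$, we let $N\in[M,4M]$ and compute $\ell_0,r,\ell,\delta$ from $M$. Let $\mathsf D$ be a fixed disc with centre $a$, compactly contained in the interior of $S$. Let $\mathsf D'$ be a smaller concentric disc, of radius $R$. A \emph{defect} in $\mathsf D$ is one of the following two perturbations $w$ of $\vp$.
\begin{itemize}
\item \emph{A pinned particle}: $w=w_a:=b(h_R-h_\delta)(\cdot-a)\ge0$.
\item \emph{A hole}: $\varrho$ is radial about $a$ in $\mathsf D$, and $\vp+w$ is the potential of a background obtained by rearranging the mass in $\mathsf D'$ radially so as to open a round hole.
\end{itemize}
By Newton's theorem, $w$ is supported in $\mathsf D'$. Here the potentials are truncated as in Subsection~\ref{S_trunc}, which changes partition functions by a factor $1+O(N^{-\infty})$. Put
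\[
\Theta_w(\varrho)=\log Z_N[\vp+w]-\log Z_N[\vp].
\]

\begin{prop}[\textbf{Locality of defects}]\label{P_defect}\leavevmode
\begin{itemize}
\item[(i)] For defects in disjoint discs, $\Theta_{\sum w_i}\simeq\sum\Theta_{w_i}$.
\item[(ii)] If two backgrounds $\varrho,\tilde\varrho$ have masses in $[M,4M]$ and agree on $\mathsf D$, then $\Theta_w(\varrho)=\Theta_w(\tilde\varrho)+O(M^{-9})$.
\end{itemize}
\end{prop}

\subsection{Dependence on $N$}
The density $\varrho^+=\varrho+\eta_R(\cdot-a)$ has mass $N+1$ and potential $\vp^+=\vp+bh_R(\cdot-a)$. Let $n^+$ be the density of the corresponding gas. By definition,
\[
n^+(a)Z_{N+1}[\vp^+]=(N+1)e^{-\vp^+(a)}Z_N[\vp^+-b\log|\cdot-a|^2].
\]
The last potential differs from $\vp+w_a$ only in $\D(a,\delta)$. That disc is occupied with probability $O(N^2\delta^2)$, by the bound on conditional densities in Lemma~\ref{L_apriori}. Thus
\begin{equation}\label{add}
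\log\frac{Z_{N+1}[\vp^+]}{(N+1)Z_N[\vp]}\simeq\Theta_{w_a}(\varrho)-\vp^+(a)-\log n^+(a).
\end{equation}

Take $S=\overline\D$, and suppose that $\varrho=M$ on a fixed small disc $\mathsf D$. The quantity $bI[\varrho^+]-bI[\varrho]-\vp^+(a)$ equals $b\int(h_R-\log|\cdot|^2)(z-a)\varrho(z)\,dA$ plus a constant depending on $R$. So it depends only on $M$, and the same is true of $\EE[\varrho^+]-\EE[\varrho]$. By \eqref{add} and Propositions~\ref{P_deform}(iii) and~\ref{P_defect}(ii), there is a number $\mu_M$ with
\[
\RR[\varrho^+]-\RR[\varrho]=\mu_M+O(M^{-9/4+}).
\]
Now move the added unit of mass to another disc in the interior of $S$. This is a path of length $O(1/M)$ for $\rho$, so by Proposition~\ref{P_deform}(ii) it changes $\RR$ by $O(M^{-5/4+})$.

We repeat these two operations to pass from $N$ to any $N'\in[N,4M]$. They do not change $L\sqrt N=\oint\sqrt\varrho\,|dz|$ or $\kappa$. We may prescribe $L\sqrt N\in[\sqrt M,2\sqrt M]$ and $\kappa\in[-1,1]$ freely. Hence Proposition~\ref{P_disc} gives
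\[
\sqrt M\,|s_{N'}-s_N|+|k_{N'}-k_N|+|A_{N'}-A_N-(N'-N)\mu_M|=O(M^{-1/4+}).
\]
The pair $N=2M$, $N'=4M$ belongs to the ranges of both $M$ and $2M$. Therefore $\mu_{2M}-\mu_M=O(M^{-5/4+})$. Summing over dyadic $M$, we obtain
\[
s_N=c_2+O(N^{-3/4+}),\qquad k_N=c_3+\err,\qquad A_N=\mu N+e+\err .
\]
This is \eqref{goal} for $\chi=1$.

\subsection{Dependence on $\chi$}
Put $\tilde\RR=\RR-\mu N-c_2L\sqrt N-c_3\kappa$. By Proposition~\ref{P_deform}(i), we may assume that $S$ is a disc with $1-\chi$ round holes, and that $\varrho$ is radial in disjoint discs $\mathsf D_i$ about them. Filling the holes radially gives a simply connected background, in which they are defects. Filling the $i$-th hole changes $I$ and $\EE$ by amounts determined by the densities in $\mathsf D_i$. So by Proposition~\ref{P_defect},
\begin{equation}\label{holes}
\tilde\RR=e+\sum_i\mathcal D_i+\err,
\end{equation}
where $\mathcal D_i$ depends only on the densities in $\mathsf D_i$, and not on $N\in[M,4M]$. In particular, we may compute $\mathcal D_i$ in a radial annulus.

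By \eqref{holes} and Proposition~\ref{P_deform}(i), the value of $\tilde\RR$ for an annulus is independent of the outer pair $(L_i,\kappa_i)$, up to $\err$. We now show that inversion preserves $\tilde\RR$.

Write $\varrho\,dA=m(x)\,dx\,d\theta/2\pi$ for $x_1\le x\le x_2$, and let $[g]=g(x_2)-g(x_1)$. Then
\[
\EE=-b\alpha\int m(\log m-x)\,dx+\Big(\frac{b\alpha^2}2-\frac1{24}\Big)\int\big((\log m)'-1\big)^2dx-\frac1{12}[\log m].
\]
Replacing $m(x)$ by $m(-x)$ preserves $L$ and $\kappa$, and it increases $\EE$ by
\begin{equation}\label{reflect}
-2b\alpha\int xm\,dx+2b\alpha^2[\log m].
\end{equation}
The reflected background has potential $Q(1/z)+\log|z|^2$, with the same energy $I_Q$. The substitution $z\mapsto1/z$ turns its partition function into $Z_N[\vp+2b\alpha x]$; only a neighbourhood of the annulus matters here.

For bounded $t$, the potential $\vp+tx$ has the same density $m$, and its endpoints are $x_i-t/(bm(x_i))+O(N^{-2})$. By Proposition~\ref{P_deform}(iv), the mean of $X[x]$ in this potential is
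\[
\int xm\,dx-\frac tb[x]-\alpha[\log m-x]+\err .
\]
Integrating over $0\le t\le2b\alpha$, we see that $\log Z_N$ also increases by \eqref{reflect}, up to $\err$.

Thus $\tilde\RR$ is independent of the inner pair as well. So every $\mathcal D_i$ equals $e'_N+\err$, with the same number $e_N'$. Since $\mathcal D_i$ does not depend on $N\in[M,4M]$, dyadic summation gives $e'_N=e'+\err$. This proves \eqref{goal} and Theorem~\ref{Thm_main}. \qed

\section{Screening}\label{S_screen}

\subsection{A priori bounds}
The following bounds are in the spirit of \cite{Am}. Let $\mathsf p(z)=\text{const}\cdot\prod_{k\ge2}|z-z_k|^{2b}e^{-\vp(z)}$ be the conditional density of $z_1$ given the other particles.

\begin{lem}[\textbf{A priori bounds}]\label{L_apriori}\leavevmode
\begin{itemize}
\item[(i)] $\mathsf p(z)\le CN(1+|z|)^{-2b}e^{-(\vp-bN\check Q)(z)}$. Near $S$, also $\mathsf p(z)\le CN^2|z-z_2|^{2b}$.
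\item[(ii)] W.o.p., all particles satisfy $\dd\le\ell_0$, we have $|\log\mathsf p(z_1)|\le\log^2N$, and every disc of radius $N^{-1/2}$ contains $O(\log^2N)$ particles.
\item[(iii)] Near $S$ we have $n\le N^{1+}$ and $|\nabla n|\le CN^4$.
\end{itemize}
\end{lem}

\begin{proof}
Near $S$ we have $\Delta\log\mathsf p\ge-CN$. The sub-mean value inequality gives $\mathsf p(z)\le CN\int_{\D(z,N^{-1/2})}\mathsf p\,dA\le CN$. The maximum principle for $\mathsf p/|z-z_2|^{2b}$ on $\D(z_2,N^{-1/2})$ then gives the second bound in (i). Fix $z_*$ in the interior of $S$. The function $\log\mathsf p+\vp-bN\check Q+b\log|z-z_*|^2$ is subharmonic off $S$ and bounded above at infinity. This gives the first bound in (i), and the first claim in (ii).

The probability that $\dd(z_1)\le\ell_0$ and $\mathsf p(z_1)<e^{-\log^2N}$ is at most $Ce^{-\log^2N}$. This gives the second claim. Jensen's formula for $\log\mathsf p$ on $\D(z_1,4N^{-1/2})$ now bounds the number of particles in $\D(z_1,2N^{-1/2})$ by $C\log^2N$, which gives the third.

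Taking expectations in the sub-mean value inequality bounds $n$. Finally $\pa n=N\,\E[\mathsf p\cdot(b\sum_{k\ge2}(z-z_k)^{-1}-\pa\vp)]$, which is $O(N^4)$ because $\mathsf p\le CN$.
\end{proof}

The bounds $\mathsf p\le CN$ and $|\nabla n|\le CN^4$ are local. The first holds wherever $\Delta\vp\le CN$, and the second wherever $|\nabla\vp|\le CN$ in addition. In particular they apply in the presence of defects.

\subsection{A weighted H\"ormander estimate}
Below, $\vp$ need not be subharmonic. We get around this by a one-variable comparison, in the manner of Helffer \cite{He}.

\begin{lem}[\textbf{Weighted estimate}]\label{L_hormander}
Let $0<b\le1$. Let $\vp$ be smooth and let $\tvp\in C^{1,1}_{\rm loc}$ be subharmonic, both with bounded Laplacian. Suppose that $\vp-\tvp$ is bounded and nonnegative, and that the measure $\mathsf m=|\mathcal V|^{2b}e^{-X[\vp]}dA^{\otimes N}$ is finite. Put $B=e^{\tvp-\vp}\Delta\tvp$. Let $\Pi$ be the orthogonal projection of $L^2(\mathsf m)$ onto the symmetric entire functions. Let $F,G\in L^2(\mathsf m)$ be symmetric.
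\begin{itemize}
\item[(i)] Suppose that $F\mathcal V$ and $G\mathcal V$ are locally Lipschitz. Let $\tau$ be Lipschitz, bounded above and below by positive constants, with $|\pa\tau|^2\le B\tau^2/4$. Then
\[
|\langle F-\Pi F,G\rangle|\le2\,\mathcal N_\tau(F)\,\mathcal N_{1/\tau}(G),\qquad\mathcal N_\tau(F)^2=\sum_j\int\frac{\tau^2}B(z_j)\,|\bp_jF|^2d\mathsf m .
\]
\item[(ii)] If $G_j\in L^2(\mathsf m)$ does not depend on $z_j$, then $\|F-\Pi F\|^2\le\sum_j\|F-G_j\|^2$.
\end{itemize}
\end{lem}

A discrete counterpart of (ii) follows from the log-concavity of powers of determinants \cite{ALOV}.

\begin{proof}
Constants in this proof may depend on $N$, $b$ and the potentials.

\emph{Step 1: regularisation.} Suppose that weights $\mathsf m_k$ increase to $\mathsf m$. The projections $\Pi_kF$ form a normal family. By Fatou's lemma and weak convergence, each limit lies in $L^2(\mathsf m)$ and has the orthogonality property of $\Pi F$. Hence $\langle\Pi_kF,G\rangle_k\to\langle\Pi F,G\rangle$, and it suffices to treat such approximations. Adding a small multiple of $|z|^2$ to both potentials, we may assume $\inf B>0$.

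For $\nu\downarrow0$, let $l(t)=\int_1^2\log(|t|^2+e^{-s/\nu})\,ds$, which decreases to $\log|t|^2$. The function $K=(1-b)\Delta l$ satisfies
\[
0\le K(t)\le\nu|t|^{-2},\qquad\int K\,dA=1-b .
\]
Put $\Psi=X[\vp]+(1-b)\sum_{j<k}l(z_j-z_k)$ and $K_{jk}=K(z_j-z_k)$. We approximate $\mathsf m$ by $|\mathcal V|^2e^{-\Psi}$. Multiplication by $\mathcal V$ identifies symmetric functions with antisymmetric functions in $L^2(e^{-\Psi})$, and it preserves the entire ones. All norms below are in this space.

Let $\omega=\sum\omega_jd\bar z_j$ be an antisymmetric, smooth, compactly supported form. Such forms are dense in the domain of $q(\omega)=\|\bp\omega\|^2+\|\bp^*\omega\|^2$ \cite{Ho}. With $D_j=\pa_j-\pa_j\Psi$, the Bochner--Kodaira identities read
\begin{align}
q(\omega)&=\sum_{j,k}\|\bp_k\omega_j\|^2+\int\Big(\sum_j\Delta\vp(z_j)|\omega_j|^2+\sum_{j<k}K_{jk}|\omega_j-\omega_k|^2\Big)e^{-\Psi},\label{BK}\\
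\|D_kw\|^2&=\|\bp_kw\|^2+\int\Big(\Delta\vp(z_k)+\sum_{m\ne k}K_{km}\Big)|w|^2e^{-\Psi}.\label{BK1}
\end{align}

\emph{Step 2: a Hardy inequality.} Put $\mathcal M(w)=\sum_k(\|\bp_kw\|^2+\|D_kw\|^2)$. We claim that, if $w$ is odd under the exchange of $z_k$ and $z_m$, then
\begin{equation}\label{hardy}
\big\|w/(z_k-z_m)\big\|^2\le C\big(\mathcal M(w)+\|w\|^2\big)
\end{equation}
uniformly for small $\nu$. This is a variant of the anyonic Hardy inequality of \cite{LuS}.

Up to a constant factor, $\mathcal M(w)$ is the energy of $we^{-\Psi/2}$ for the unitary connection $d+\frac12(\bp\Psi-\pa\Psi)$. Write $z_k=s+t/2$ and $z_m=s-t/2$. The region $|t|\ge t_0$ is controlled by $\|w\|^2$. The region where some third particle has $|z_i-s|\le|t|$ is controlled by the diamagnetic inequality and Hardy's inequality in $\mathbb R^4$, applied in the variables $(t,z_k-z_i)$.

The remaining region is a union of circles $|t|=\text{const}$. The flux through such a circle is $\mathsf a=\int_{|t'|<|t|}\Delta_{t'}\Psi\,dA\in[0,1-b]+O(t_0^2+\nu)$. So $|\mathsf a|\le1-b/2$ for small $t_0$ and $\nu$. Since $\Psi$ is even in $t$, the gauge change that makes the connection constant along the circle preserves oddness. Odd Fourier modes are at distance at least $b/2$ from $\mathsf a$. Thus the angular energy is at least $b^2/(4|t|^2)$ times the squared norm on the circle. This proves \eqref{hardy}.

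\emph{Step 3: coercivity.} The functions $\omega_k+\omega_m$ and $\omega_j$, $j\ne k,m$, are odd under the exchange of $z_k$ and $z_m$. Let $\mathcal O$ be the sum of $\int K_{km}|w|^2e^{-\Psi}$ over these functions $w$ and over all $k<m$. By \eqref{hardy}, and then by \eqref{BK}, \eqref{BK1} and the parallelogram law,
\[
\mathcal O\le C\nu\Big(\sum_j\mathcal M(\omega_j)+\|\omega\|^2\Big)\le C\nu\big(q(\omega)+\mathcal O+\|\omega\|^2\big).
\]
The same identities give $\sum_j\|D_j\omega_j\|^2\le q(\omega)+\mathcal O/2$.

Next, $\tilde\Psi=\Psi-(\vp-\tvp)(z_j)$ satisfies $\tilde\Psi\le\Psi$ and $\Delta_j\tilde\Psi\ge\Delta\tvp(z_j)$. Put $g=\omega_je^{-\Psi}$. The identity \eqref{BK1} for the weight $\tilde\Psi$ gives
\[
\|D_j\omega_j\|^2=\int|\pa_jg|^2e^\Psi\ge\int|\pa_jg|^2e^{\tilde\Psi}\ge\int\Delta\tvp(z_j)|g|^2e^{\tilde\Psi}=\int B(z_j)|\omega_j|^2e^{-\Psi}.
\]
For a function $\tau$ on $\C$, write $(\tau\omega)_j=\tau(z_j)\omega_j$. Since $\inf B>0$, we conclude that
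\begin{equation}\label{coerc}
\|\sqrt B\,\omega\|^2\le\sum_j\|D_j\omega_j\|^2\le(1+C\nu)\,q(\omega).
\end{equation}

\emph{Step 4: conclusion.} By \eqref{coerc}, $\bp^*$ has closed range. So there is an antisymmetric $\omega$ with $\bp\omega=0$ and $\bp^*\omega=(F-\Pi F)\mathcal V$. Since $G_j\mathcal V$ is holomorphic in $z_j$,
\[
q(\omega)=\|(F-\Pi F)\mathcal V\|^2=-\sum_j\langle D_j\omega_j,(F-G_j)\mathcal V\rangle .
\]
The Cauchy--Schwarz inequality and \eqref{coerc} give (ii).

For (i), the polarised form of \eqref{BK} gives
\[
\re\langle\mathcal V\bp F,\tau^2\omega\rangle=\re q(\omega,\tau^2\omega)=q(\tau\omega)-\big\||\pa\tau|\,\omega\big\|^2-\sum_{j<k}\int K_{jk}\big(\tau(z_j)-\tau(z_k)\big)^2\re(\omega_j\bar\omega_k)\,e^{-\Psi}.
\]
The last sum is $O(\nu)\|\omega\|^2$. By \eqref{coerc}, the right-hand side is at least $\frac12\|\sqrt B\,\tau\omega\|^2$ for small $\nu$. Hence $\|\sqrt B\,\tau\omega\|\le2\mathcal N_\tau(F)$. Finally, $\langle(F-\Pi F)\mathcal V,G\mathcal V\rangle=\langle\omega,\mathcal V\bp G\rangle$, and (i) follows.
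\end{proof}

\subsection{Exponential screening}\label{S_trunc}
To remove $\Pi$, we truncate the potential. We keep $\vp-bN\check Q$ unchanged for $\dd\le\ell_0$. We replace it by $N\ell_0^2+\log(1+|z|^2)$ for $\dd\ge2\ell_0$, and take a smooth convex combination in between. The proof of Lemma~\ref{L_apriori} applies to the truncated gas. Both gases therefore lie in $\{\dd\le\ell_0\}$ w.o.p., and conditionally on this event they coincide. So we can pass freely between them for polynomially bounded observables, and we can alter test functions in $\{\dd>\ell_0\}$.

Let $\vp$ be truncated, and put $\tvp=bN\check Q+\log(1+|z|^2)-C_0$ with $C_0$ large. Then
\begin{equation}\label{adm}
0\le\vp-\tvp\le CN^{2\eps},\qquad\Delta\tvp\ge(1+|z|^2)^{-2},\qquad\tvp=(bN+1)\log|z|^2+O(1)\quad(z\to\infty).
\end{equation}
We call a pair with these properties \emph{admissible}. A closed set is \emph{conducting} if $\vp-\tvp\le C$ and $\Delta\tvp\ge N/C$ on it. The droplet is conducting. Adding $w_a$ to $\vp$ preserves admissibility. A convex combination of admissible pairs is admissible, and a set that is conducting for all of them is conducting for it.

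Call a symmetric $F$ \emph{tame} if $F\mathcal V$ is locally Lipschitz and both $\sup|F|$ and $\E\sum_j(1+|z_j|)^4|\bp_jF|^2$ are bounded by a fixed power of $N$. Let $K_F$ be a closed set such that $\bp_jF=0$ whenever $z_j\notin K_F$. We say that $F$ is \emph{local} in a set if it depends only on the particles there. Two sets are \emph{separated} if every path between them has length at least $r$ inside a given conducting set.

\begin{prop}[\textbf{Screening}]\label{P_screen}
For an admissible pair, the following hold.
\begin{itemize}
\item[(i)] If $F,G$ are tame and $K_F,K_G$ are separated, then $\Cov(F,\bar G)=O(N^{-\infty})$.
\item[(ii)] $\E|F-\E F|^2\le\sum_j\E|F-G_j|^2$ if $G_j$ does not depend on $z_j$. In particular, $\E|X[f]-\E X[f]|^2\le\E X[|f|^2]$.
\end{itemize}
\end{prop}

\begin{proof}
In each variable the weight decays like $|z|^{-2-2b}$. As $b\le1$, the only square integrable entire functions are the constants. So $\Pi=\E$, and (ii) is Lemma~\ref{L_hormander}(ii).

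For (i), let $\mathsf g(z)$ be the infimum, over paths from $K_F$ to $z$, of the length inside the conducting set. Apply Lemma~\ref{L_hormander}(i) with $\tau=\exp(c\sqrt N\min(\mathsf g,r))$ and $c$ small. By \eqref{adm}, the covariance is at most $N^C\exp(CN^{2\eps}-cN^{3\eps})$.
\end{proof}

We record two consequences.

First, let $F$ be tame and local in a disc. Let $X[g]$ be tame, with $g$ harmonic in a larger concentric disc, and suppose that the annulus between the discs is conducting and has width at least $2r$. Write $g$ there as a holomorphic plus an antiholomorphic function, and cut both off. Then (i), applied to $F$ and to $\bar F$, gives
\begin{equation}\label{harm}
\Cov(F,X[g])=O(N^{-\infty}).
\end{equation}

Second, consider the gas of a background. Let $\Omega$ be a component of $S^c$, and let $f$ be a layer function along $\pa\Omega$ with $X[f]$ tame. Let $g$ and $g_\Omega$ be smooth functions with bounds independent of $N$, and suppose that $g_\Omega$ is bounded and harmonic in $\Omega$. For a wide enough layer cutoff $\gamma$ along $\pa\Omega$,
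\begin{equation}\label{edgeloc}
\Cov(X[f],X[g])=\Cov\big(X[f],X[\gamma(g-g_\Omega)]\big)+O(N^{-\infty}).
\end{equation}
Indeed, $\Omega$ is simply connected on the sphere. So $g_\Omega=g_1+\bar g_2$ with $g_1,g_2$ smooth, bounded and holomorphic in $\Omega$. In the layer we have $\bp g_i=O(N^{-\infty})$, and the rest of $\supp\bp g_i$ is separated from $\supp f$. The function $(1-\gamma)(g-g_\Omega)$ has one part in $\Omega$, where w.o.p.\ there are no particles, and another part separated from $\supp f$.

A layer contains $N^{1/2+}$ particles. So \eqref{edgeloc} and Proposition~\ref{P_screen}(ii) give
\begin{equation}\label{edgebd}
|\Cov(X[f],X[g])|\le N^{(1-k)/2+}\sup|f|+O(N^{-\infty})\qquad\text{if }g-g_\Omega=O(|\dd|^k).
\end{equation}

\subsection{Proof of Proposition~\ref{P_defect}}
The potentials $\vp+sw_1+tw_2$, $0\le s,t\le1$, are convex combinations of admissible ones. The mixed derivative of $\log Z_N$ is $\Cov(X[w_1],X[w_2])$, which is $O(N^{-\infty})$ by screening. The same argument applies when $w_2$ is a sum of defects. This proves (i).

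Suppose that $\varrho$ and $\tilde\varrho$ have the same mass. The difference of their potentials is harmonic in $\mathsf D$. The same interpolation, now with \eqref{harm}, gives $\Theta_w(\varrho)\simeq\Theta_w(\tilde\varrho)$.

It remains to add one unit of mass, in a disc with centre $a'$ that is disjoint from $\mathsf D$. Apply \eqref{add} at $a'$ to both $\vp$ and $\vp+w$, and subtract:
\[
\Theta_w(\varrho^+)-\Theta_w(\varrho)\simeq\Theta_{w+w_{a'}}-\Theta_w-\Theta_{w_{a'}}-\log\frac{n^+_w(a')}{n^+(a')} .
\]
Here $n^+_w$ is the density for $\vp^++w$. The first three terms cancel by (i). Along $\vp^++tw$, the derivative of $\E X[\eta_\delta(\cdot-a')]$ is $O(N^{-\infty})$ by screening. The bound on $\nabla n$ then gives $n_w^+(a')\simeq n^+(a')$. Also $n^+(a')\ge cN$, by Proposition~\ref{P_bulk}(i) below, whose proof does not use defects. Summing at most $3M$ such steps proves (ii). \qed

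\section{Ward identities and fine asymptotic behaviour}\label{S_ward}

\subsection{The loop equation}
For a smooth compactly supported $v$, put $k_v(z,w)=\frac{v(z)-v(w)}{z-w}$ and $k_v(z,z)=\pa v(z)$. Let
\[
G_v=X[\pa v]+\frac b2\sum_{j\ne k}k_v(z_j,z_k).
\]
Integration by parts gives the Ward identity (see \cite{ZW,AHM})
\begin{equation}\label{ward}
\E\big[(G_v-X[v\pa\vp])F\big]=-\E\sum_jv(z_j)\pa_jF .
\end{equation}
It also holds for $v$ of polynomial growth, since $Q$ grows quadratically. By Lemma~\ref{L_apriori}(i), $G_v$ is tame, with $K_{G_v}=\supp\bp v$.

Let $\mathcal L_v=\sum_j(v(z_j)\pa_j+\overline{v(z_j)}\,\bp_j)$. Suppose that $F$ and $\bar F$ are tame and local in a set separated from $\supp\bp v$. Then screening removes $G_v$ from \eqref{ward} and from its conjugate, so
\begin{equation}\label{locward}
\E\,\mathcal L_vF\simeq\Cov\big(F,X[2\re(v\pa\vp)]\big).
\end{equation}

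Let $f_y(z)=\pa h_\delta(y-z)$, which equals $1/(y-z)$ for $|y-z|\ge\delta$. Define
\[
J(y)=\Fl[f_y],\qquad j(y)=\E J(y),\qquad T(y)=\Cov(J(y),J(y)).
\]
We have $K_{J(y)}=\overline\D(y,\delta)$. Lemma~\ref{L_apriori} gives the crude bound $\E|J(y)|^2\le N^{2+}$. It also gives $\E|X[g]|^2\le N^{1+}$ if $|g|\le C|f_y|$ and $g$ is supported in $\D(y,Cr)$.

By Cauchy's formula, a bounded function $g$ with compactly supported $\bp g$ satisfies
\begin{equation}\label{cauchy}
\Fl[g]\simeq-\int\bp g\,J\,dA .
\end{equation}
Similarly, $k_v(z,w)=-\int\bp v(y)f_y(z)f_y(w)\,dA(y)+O(\sqrt\delta\|v\|_{C^2})$ if $z=w$ or $|z-w|\ge\sqrt\delta$. For the other pairs the error is $O(\|v\|_{C^1}\log N)$, and their expected number is $O(N^3\delta)$. Put
\[
\Xi v(z)=\int\frac{v(w)}{z-w}\,d\sigma(w)+v(z)\,\pa(Q-\check Q)(z).
\]
Take $F=1$ in \eqref{ward}, and expand the double sum around $N\sigma$. The terms of order $N^2$ cancel. For $\|v\|_{C^2}\le N^5$ we obtain
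\begin{equation}\label{loop}
bN\,\E\Fl[\Xi v]\simeq b\alpha N\int\pa v\,d\sigma-b\alpha\int\Delta v\;j\,dA-\frac b2\int\bp v\,(j^2+T)\,dA .
\end{equation}

\subsection{The bulk}
Put $\sss[w]=\pa^2w-\frac12(\pa w)^2$, so that $\sss[\log|\psi'|^2]$ is the Schwarzian derivative of $\psi$. In this subsection we write $n$ for $n*\eta_\delta$. The two differ by $O(N^4\delta)$.

\begin{prop}[\textbf{Bulk asymptotics}]\label{P_bulk}
Uniformly for bulk points $y$, the following hold.
\begin{itemize}
\item[(i)] $n=N\rho+O(N^{1/2+})$ and $\nabla(n/\rho)=O(N^{1/2+})$. Where $u$ is harmonic, $\nabla(n/\rho)\simeq0$.
\item[(ii)] $\Cov(J(y),X[g])=-\frac1b\pa g(y)+O(N^{-1/2+}\|g\|_{C^2})$.
\item[(iii)] $T=\frac1{6b}\sss[u]+O(N^{-1/2+})$.
\item[(iv)] $j=\alpha\,\pa u+\err$.
\end{itemize}
\end{prop}

\begin{proof}
Let $F$ be local in $\D(y,Cr)$, with $F$ and $\bar F$ tame. Let $v$ be bounded and holomorphic in a disc $\D'=\D(y,C'r)$, where $C'$ is large enough. We cut $v$ off and apply \eqref{locward}. In $\D'$ we have $\Delta\re(v\pa\vp)=bN\re\pa(\rho v)$. So $\re(v\pa\vp)$ is harmonic there, up to a function of size $CNr^2\sup_{\D'}|\re\pa(\rho v)|$. The disc contains $N^{0+}$ particles w.o.p. By \eqref{harm},
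\begin{equation}\label{killing}
|\E\,\mathcal L_vF|\le N^{0+}\sup_{\D'}|\re\pa(\rho v)|\;\E|F|+O(N^{-10}).
\end{equation}
Choose a local holomorphic coordinate $\psi$ with $\psi(y)=0$ and $\psi'(y)=\sqrt{\rho(y)}$, such that $\pa^k\log\psi'=\pa^ku$ at $y$ for $k=1,2$. Then
\[
\rho=|\psi'|^2\big(1+\text{const}\cdot|\psi|^2+O(|\psi|^3)\big).
\]

(i) Take $F=X[\eta_\delta(\cdot-y)]$ and $v=e^{i\theta}/\psi'$. Then $\pa(\rho v)$ vanishes at $y$ and is $O(r)$ in $\D'$. Also $\E\mathcal L_vF\simeq-2\re\pa(nv)(y)$. So \eqref{killing} gives the gradient bound. If $u$ is harmonic, we can arrange $\rho=|\psi'|^2$, and then $\pa(\rho v)=0$. Finally, the bulk is connected and contains all but $N^{1/2+}$ of the mass. This gives the estimate of $n$.

(ii) Take cutoffs $\gamma_1,\gamma_2$, radial in the coordinate $\psi$ and supported in $\D(y,Cr)$. We require $\gamma_1=1$ on $\D(y,2r)$, and $\gamma_2=1$ within distance $2r$ of $\supp\gamma_1$. Screening gives
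\begin{equation}\label{cut}
\Cov(J(y),X[g])\simeq\Cov(J(y),X[\gamma_1g])\simeq\Cov(X[\gamma_2f_y],X[\gamma_1g]).
\end{equation}
If $g=O(|z-y|^2)$, this is $O(N^{1/2+}r^2)=O(N^{-1/2+})$. If $g$ is antiholomorphic in $\D(y,2r)$, it is $O(N^{-\infty})$ by screening. So it suffices to check one function with $\pa g(y)\ne0$.

Use the conjugate of \eqref{ward}, with $v=\gamma_1$ and $F=J(y)$. Screening removes $\overline{G_v}$, and $\bp f_y=-\eta_\delta(y-\cdot)$. We get $bN\Cov(J(y),X[\bp Q])\simeq-n(y)$. By (i), this is the claim for $g=\bp Q$.

(iii) Near $y$ we have $f_y=f^\circ+g+O(1_{\D(y,2\delta)})$, where
\[
f^\circ(z)=f_y\Big(y+\frac{\psi(z)}{\psi'(y)}\Big),\qquad g(z)=\frac1{y-z}+\frac{\psi'(y)}{\psi(z)} .
\]
The function $g$ is holomorphic, and $g'(y)=-\frac16\sss[u](y)$. By \eqref{cut} and \eqref{harm},
\[
T(y)\simeq\Cov(J(y),X[\gamma_1g])+\Cov(X[\gamma_2f^\circ],X[\gamma_1f^\circ]).
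\]
By (ii), the first term is $\frac1{6b}\sss[u](y)+O(N^{-1/2+})$. For the second, take the rotation field $v=i\psi/\psi'$, which has $\re\pa(\rho v)=O(r^3)$. Each $X[\gamma_kf^\circ]$ is an eigenfunction of $\mathcal L_v$ with eigenvalue $-i$, and their product has eigenvalue $-2i$. By \eqref{killing}, the means of the factors are $O(N^{-1+})$, and the mean of the product is $O(N^{-1/2+})$.

(iv) Let $v$ be supported in the bulk. Then $\bp\,\Xi v=\rho v$ and $\bp j\simeq n-N\rho$. Integrating by parts in \eqref{loop}, we get
\[
\int v\,nj\,dA\simeq\alpha\int v\,\pa n\,dA+\frac12\int\bp v\;T\,dA .
\]
Take $v=\eta_R(\cdot-y)/\rho$ with $R=N^{-3/4}$, and use (i) and (iii). Since $\bp j=O(N^{1/2+})$, the value $j(y)$ differs from $\eta_R*j(y)$ by $O(RN^{1/2+})$. Therefore
\[
|j(y)-\alpha\,\pa u(y)|\le N^{-1/4+}+N^{-1/2+}\sup_{\D(y,R)}|j| .
\]
Start from $|j|\le N^{1+}$. Three iterations show that $j$ is bounded, and one more gives (iv).
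\end{proof}

\subsection{The exterior}
For $f\in C_c^\infty$, choose smooth bounded functions $f_1,f_2$, holomorphic off $S$, such that $f_3=f-f_1-\bar f_2$ vanishes on $\pa S$. This decomposition is taken from \cite{AHM}. The next two formulas are known without this rate \cite{LS18,BBNY}.

\begin{prop}[\textbf{Global fluctuations}]\label{P_global}
There is an absolute constant $k$ such that, for $f,g$ bounded in $C^k$,
\begin{align}
\Cov(X[f],X[g])&=\frac1b\int_S\big(\bp(f-\bar f_2)\,\pa g+\pa\bar f_2\,\bp g\big)dA+\err,\label{cov}\\
\E\Fl[f]&=\alpha\int_S\big(\Delta f-\bp(f-\bar f_2)\,\pa u-\pa\bar f_2\,\bp u\big)dA+\err.\label{mean}
\end{align}
Moreover, for bounded $y$ with $\dd(y)\ge\ell$ and for an absolute constant $k'$,
\begin{equation}\label{ext}
j=\alpha\,\pa U+O(N^{-1/4+}\dd^{-k'}),\qquad T=\frac1{6b}\sss[u_e]+O(N^{-1/4+}\dd^{-k'}).
\end{equation}
\end{prop}

\begin{proof}
Let $\gamma$ be a layer cutoff. W.o.p.,
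\[
X[f]=X[f_1+(1-\gamma)1_Sf_3]+X[\bar f_2]+X[\gamma f_3].
\]
Apply \eqref{cauchy} to the first term and its conjugate to the second. At bulk points we use Proposition~\ref{P_bulk}. In the layer, $\bp f_1$ and $\bp f_2$ vanish to high order, so the crude bound on $J$ suffices. By Proposition~\ref{P_screen}(ii), the last term has variance at most $N^{1/2+}\ell^2$.

This gives \eqref{cov} with an extra error $N^{-1/4+}$ times the standard deviation of $X[g]$. Taking $g=\bar f$ shows that this standard deviation is bounded. So \eqref{cov} holds.

In the same way,
\begin{equation}\label{mean0}
\E\Fl[f]=-\alpha\int_S\big(\bp(f-\bar f_2)\,\pa u+\pa\bar f_2\,\bp u\big)dA+\E\Fl[\gamma f_3]+\err .
\end{equation}
The term $\E\Fl[\gamma f_3]$ is $O(N^{0+})$ in general, and $O(N^{-1/2+})$ if $f_3=O(\dd^2)$. Applying \eqref{cov} and \eqref{mean0} to $f_y$, cut off near $y$, we see that $j$ and $T$ are $O(N^{0+}\dd^{-k_0})$ for $\dd\ge\ell$, with $k_0$ absolute.

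Now choose $v$ with $\rho v=\bp f_3$ on $\pa S$, such that $\bp v$ vanishes there to a high fixed order. By \eqref{loop} and the bounds just obtained,
\[
\E\Fl[\Xi v]=\alpha\int_S\rho\,\pa v\,dA+O(N^{-1+}).
\]
Off $S$, the function $f_3-v\,\pa(Q-\check Q)$ is $O(\dd^2)$, because it and its $\bp$ vanish on $\pa S$. So \eqref{mean0} applies to $f-\Xi v$, with the same $f_2$ and a negligible layer term. We add the two results, and use $\bp\,\Xi v=\rho v$ on $S$ and $\int_S\pa(\rho v)\,dA=\int_S\Delta f_3\,dA=\int_S\Delta f\,dA$. This gives \eqref{mean}.

For \eqref{ext}, let $y$ lie in the component $\Omega$ of $S^c$, and take $f=g=f_y$. On the other components we take $f_2=0$. On $\Omega$ we take
\[
f_1(z)=\frac1{y-z}-\frac{\psi'(y)}{\psi(y)-\psi(z)},\qquad\bar f_2(z)=\frac{\psi'(y)\overline{\psi(z)}}{\psi(y)\overline{\psi(z)}-1}.
\]
Write $U=U_1+\bar U_1$ in $\Omega$, with $U_1$ holomorphic. We apply Stokes' formula, with $\pa\Omega$ oriented as part of $\pa S$, and then take residues at $y$. The main terms of \eqref{cov} and \eqref{mean} become
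\[
\frac1{2\pi ib}\oint_{\pa\Omega}\frac{f_1(z)\,dz}{(y-z)^2}=-\frac{f_1'(y)}b=\frac{\sss[u_e](y)}{6b},\qquad\frac\alpha{2\pi i}\oint_{\pa\Omega}\bar f_2\,du=\frac\alpha{2\pi i}\oint_{\pa\Omega}\frac{dU_1(z)}{y-z}=\alpha U_1'(y).\qedhere
\]
\end{proof}

\subsection{Variation of the free energy}
Let $\hat u$ equal $u$ on $S$ and $u_e$ off $S$. Define
\[
\mathcal A(v)=b\alpha N\int\pa v\,d\sigma+\int_{\C\setminus\pa S}\bp v\,\Big(b\alpha^2\sss[U]-\frac1{12}\sss[\hat u]\Big)dA .
\]
Suppose that $\|v\|_{C^2}\le C$, and that on $\{\dd\ge-\ell\}$ both $\bp v$ and $\Delta v$ are $O(|\dd|^k)$ for every $k$. Insert Proposition~\ref{P_bulk} and \eqref{ext} into \eqref{loop}, and use the crude bound for $|\dd|\le\ell$. We obtain
\begin{equation}\label{var}
bN\,\E\Fl[\Xi v]=\mathcal A(v)+\err .
\end{equation}

\begin{lem}[\textbf{Variation of the explicit terms}]\label{L_var}
Let $v\in C_c^1$ be smooth up to $\pa S$ from both sides, with $\bp v=0$ on $\pa S$. If the background is pushed forward by the flow of $v$, then $\dot\EE=2\re\mathcal A(v)$.
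\end{lem}

\begin{proof}
The Jacobian gives $\frac d{dt}\int u\,d\sigma=-2\re\int\pa v\,d\sigma$, which accounts for the first term.

Say that a function $w$ is \emph{transported} if $\dot w=-2\re(v\pa w+\pa v)$, as is the case for $u$. Let $D$ be $S$ or a component of $S^c$, moving with the flow. Integration by parts gives, for transported $w$,
\[
\frac d{dt}\int_D|\pa w|^2dA=4\re\int_D\bp v\;\sss[w]\,dA-\frac1\pi\oint_{\pa D}w\,d(\im\pa v).
\]
Suppose first that $U$ and $u_e$ are transported. The boundary terms for $U$ cancel, because $U$ is continuous. Along the flow, $u-u_e$ is constant on $\pa S$ and $\dot\vartheta=\im\pa v$. So the boundary terms for $\hat u$ cancel the derivative of $\frac1\pi\oint(u-u_e)\,d\vartheta$. This gives the stated formula.

It remains to check that the true variations give the same result. For $U$, the difference vanishes on $S$, and the Dirichlet principle applies. For $u_e$, call the difference $w$. In a component $\Omega$, it changes the bracket in \eqref{F} by
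\[
-\frac1\pi\oint_{\pa\Omega}w\,\Big(\tfrac12\pa_nu_e\,|dz|+d\vartheta\Big)=\pm\frac1\pi\oint_{\pa\Omega}w\,|d\psi| .
\]
Both variations preserve the length $\oint e^{u_e/2}|dz|=2\pi$, since the flow is conformal on $\pa S$. Hence the last integral vanishes.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P_deform}]
Part (iv) is \eqref{mean} with $f_2=0$.

For (iii), let $g$ be a fixed test function supported where $u$ is harmonic, and put $v=\bp g/\rho$. Then $\Xi v=g$. Also $\mathcal A(v)=0$, because $\Delta u=0$ and $\sss[u]$ is holomorphic. So $\E\Fl[g]=O(N^{-5/4+})$ by \eqref{var}. By Proposition~\ref{P_bulk}(i), $n/\rho$ is constant there up to $O(N^{-10})$. This proves (iii).

For (i) and (ii) we use two kinds of deformation.

\emph{Flows that are conformal along the boundary.} Let $\bp v$ vanish to infinite order on $\pa S$, and push the background forward by $v$. Then $\Xi v$ is smooth, and $\dot Q=-2\re\Xi v$ on $S$, hence to infinite order on $\pa S$. By \eqref{Rdot}, \eqref{var} and Lemma~\ref{L_var}, we have $\dot\RR=\err$.

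The flow preserves the metric $\rho|dz|^2$ to infinite order along $\pa S$. So it preserves $L_i$, and also the total geodesic curvature $\pm2\pi+\kappa_i/2$ of $\Gamma_i$. By Borel's lemma, every smooth isotopy of the parametrised boundary is realised by such fields. We can therefore move $S$ to any given circular domain of the same connectivity, in such a way that $\rho$ becomes constant on each circle.

\emph{Changes of density that vanish on the boundary.} Fix $S$, and let $\dot\rho=0$ on $\pa S$. Off $S$, the derivative of $\check Q$ is bounded and harmonic. So it equals $g+\bar g$, with $g$ smooth, bounded and holomorphic off $S$. The function $h=\dot Q-g-\bar g$ has zero Cauchy data on $\pa S$, and $\Delta h-\dot\rho$ vanishes there to infinite order. Thus
\[
h=\tfrac23\,\pa_n\dot\rho\;\dd^3+O(\dd^4),
\]
where $\pa_n\dot\rho$ is extended constantly along normals. The field $v=-1_S\,\rho^{-1}\bp(g+h/2)$ is $O(\dd^2)$, and its flow produces the variation $\dot\rho$.

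Let $\gamma$ be a layer cutoff, and define $\tilde v$ like $v$, with $(1-\gamma)h$ in place of $h$. Then \eqref{var} applies to $\tilde v$, and $\mathcal A(\tilde v)-\mathcal A(v)=O(N\ell^3)$. On $\{\dd\le\ell_0\}$ we have $\dot Q=-2\re\Xi\tilde v+\gamma h+\text{const}$. Since $N\,\E\Fl[\gamma\,O(\dd^4)]=O(N^{-1/2+})$, we obtain
\begin{equation}\label{layer}
\dot\RR=-\tfrac23\,bN\,\E\Fl[\gamma\,\pa_n\dot\rho\;\dd^3]+\err .
\end{equation}
This proves (ii).

For (i), the first kind of deformation reduces us to two densities on the same circular domain. They have the same constant boundary values and the same $\kappa_i$. We interpolate linearly. On each circle, with angular variable $\theta$, the function $\pa_n\dot\rho$ has mean zero. So it equals $\pa_\theta A$ for a periodic function $A$.

Put $f=\gamma A\dd^3$ along that circle, and let $\Omega$ be the adjacent component of $S^c$. Apply \eqref{locward} to the rotation field about the centre, cut off inside $S$ so that it remains holomorphic near $\overline\Omega$. This gives
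\[
\E X[\pa_\theta f]\simeq bN\Cov(X[f],X[\pa_\theta Q]).
\]
In $\Omega$, the function $\pa_\theta\check Q$ is bounded and harmonic. Moreover $\pa_\theta(Q-\check Q)=O(\dd^3)$, because $\rho$ is constant on the circle. By \eqref{edgebd}, $\E X[\pa_\theta f]=O(N^{0+}\ell^3)$. Also $N\int\pa_\theta f\,d\sigma=O(N\ell^5)$. Therefore \eqref{layer} is $\err$, which proves (i).
\end{proof}

\section{The edge of a disc}\label{S_edge}

In this section we prove Proposition~\ref{P_disc}. By Proposition~\ref{P_deform}(i), it suffices to treat radial densities on the closed unit disc. We first take a smooth family of radial subharmonic potentials, with bounded Laplacian and quadratic growth, such that
\[
Q=x+\tfrac\lambda2x^2\qquad\text{for }|x|\le x_* .
\]
Here $x_*>0$ is fixed and $\lambda$ ranges over a compact interval in $(0,\infty)$. In this collar $u=\log\lambda-x$ is harmonic. We have $L=2\pi\sqrt\lambda$ and $\kappa=-4\pi$. Put
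\[
\Lambda=N\lambda,\qquad x_0=\alpha/\Lambda,\qquad\xi=x-x_0 .
\]
Let $\gamma_*$ be a fixed radial cutoff, supported in the collar and equal to $1$ near $x=0$. By Proposition~\ref{P_deform}(iv),
\begin{equation}\label{m01}
\E\Fl[\gamma_*]=\alpha+\err,\qquad\E\Fl[\gamma_*x]=\alpha+\err .
\end{equation}
By Proposition~\ref{P_deform}(iii), replacing $\gamma_*$ by a layer cutoff changes $\E\Fl[\gamma_*x^p]$ by $O(N^{-5/4+})$.

\subsection{Scaling of the edge profile}
The next lemma says that the profile centred at $x_0$ has no correction of relative order $N^{-1/2}$. Such a correction would change the coefficient of $\log N$.

\begin{lem}[\textbf{Scaling of the edge profile}]\label{L_scale}
Let $f=f_0(\sqrt\Lambda\,\xi)$, where $f_0$ is smooth, real and independent of $\lambda$. Suppose that $f_0$ is supported in $[-CN^{4\eps},CN^{4\eps}]$ and that $|f_0|+|f_0'|\le N^{0+}$. Then, at fixed $N$,
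\[
\Lambda\,\pa_\Lambda\E X[f]=\tfrac12\E X[f]+\err .
\]
\end{lem}

\begin{proof}
For real radial $f,g$, let $C_k(f,g)=\Cov(X[fe^{-ik\theta}],X[ge^{ik\theta}])$. By reflection symmetry, $C_k=C_{-k}$. By \eqref{edgeloc}, only the values of $g$ in a layer matter. Also $C_1(f,e^{-x/2})\simeq0$, because $1/\bar z$ is bounded and harmonic outside the disc. Direct differentiation gives
\begin{equation}\label{Lder}
\Lambda\pa_\Lambda\E X[f]\simeq\E X[\tfrac12\xi f'+x_0f']-\tfrac12b\Lambda\,C_0(f,\xi^2+2x_0\xi).
\end{equation}
We compute $C_0(f,\xi^2)$ in three steps.

\emph{Step 1: M\"obius identities.} For $v=z,z^2,1$, the function $G_v$ equals, respectively, a constant, $(2+b(N-1))X[z]$, and $0$. In the collar, $z\pa\vp=b(N+\Lambda x)$. Apply \eqref{ward} with $F=X[f]$, $X[fe^{-i\theta}]$ and $X[fe^{i\theta}]$, respectively. This gives
\begin{align*}
b\Lambda\,C_0(f,\xi)&\simeq\E X[f'],\\
b\Lambda\,C_1\big(f,e^{\xi/2}(\xi-x_0)\big)&\simeq\E X[e^{\xi/2}(f'-f/2)],\\
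b\Lambda\,C_1\big(f,e^{-\xi/2}(\xi-x_0)\big)&\simeq\E X[e^{-\xi/2}(f'+f/2)].
\end{align*}
In the last line, we adjusted the constant using $C_1(f,e^{-x/2})\simeq0$. We now expand in $\xi$ and bound the errors by \eqref{edgebd}.

The last line, together with $C_1(f,e^{x/2})\simeq e^{x_0/2}C_1(f,2\sinh(\xi/2))$, gives
\begin{equation}\label{first}
b\Lambda\,C_1(f,\xi)=\E X[f']+O(N^{1/2+}),\qquad b\Lambda\,C_1(f,e^{x/2})=\E X[f']+O(N^{1/2+}).
\end{equation}
Note that $\E X[f']=O(N^{1+})$. The difference of the last two lines, combined with \eqref{first}, gives
\begin{equation}\label{C1}
b\Lambda\,C_1(f,\xi^2)=\E X[\xi f'-f]+x_0\,\E X[f']+O(N^{-1/2+}).
\end{equation}

\emph{Step 2: from mode $1$ to mode $0$.} Let $g=\gamma\xi^2$, with $\gamma$ a wide layer cutoff. We apply Lemma~\ref{L_hormander} to the untruncated potential, with $\tvp=\vp$ and with the measure normalised. Put
\[
e_k=\big\langle(1-\Pi)X[ge^{ik\theta}],X[fe^{ik\theta}]\big\rangle .
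\]
The projection $\Pi$ commutes with rotations. A symmetric entire function of angular momentum $k$ is a homogeneous polynomial of degree $k$. It is zero for $k=-1$, a constant for $k=0$, and a multiple of $X[z]$ for $k=1$. Hence
\[
e_{-1}=C_1(f,g),\qquad e_0=C_0(f,g),\qquad e_1=C_1(f,g)-P,\qquad P=\frac{C_1(f,e^{x/2})\,C_1(g,e^{x/2})}{\E|X[z]|^2}.
\]
Let $\mathsf b(\theta)$ be an even periodic bump of width $N^{-1/2}$ and mean one. Put
\[
H(s)=\big\langle(1-\Pi)X[g\,\mathsf b(\theta-s)],X[f\,\mathsf b(\theta)]\big\rangle .
\]
For $|k|\le1$, the $k$-th Fourier coefficient of $H$ is $(1+O(1/N))e_k$. Lemma~\ref{L_hormander}(ii) gives $|H|\le N^{0+}$ and $|e_k|\le N^{-1/2+}$. On both sides of the edge we have $\Delta\vp\ge cN$. So we may use Lemma~\ref{L_hormander}(i) with $\tau=\exp(c\sqrt N\min(\operatorname{dist}(z,\supp f\mathsf b),r))$. It shows that $H(s)=O(N^{-\infty})$ for $\ell\le|s|\le\pi$.

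It follows that $e_1+e_{-1}-2e_0=O(\ell^3N^{0+})$. In other words,
\begin{equation}\label{kink}
C_0(f,g)=C_1(f,g)-\tfrac12P+O(N^{-3/2+}).
\end{equation}

\emph{Step 3: the value of $P$.} By \eqref{cov}, $\E|X[z]|^2=1/b+\err$. We can apply \eqref{first} to $\Lambda g$ in place of $f$. Together with \eqref{m01}, this gives
\[
b\Lambda\,C_1(g,e^{x/2})=\E X[g']+O(N^{-1/2+})=2\alpha+\err .
\]
So $\frac12b\Lambda P=x_0\,\E X[f']+\err$. This cancels the second term on the right of \eqref{C1}. By \eqref{kink},
\[
b\Lambda\,C_0(f,\xi^2)=\E X[\xi f'-f]+\err .
\]
Inserting this and the first M\"obius identity into \eqref{Lder} proves the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{P_disc}}
Apply Lemma~\ref{L_scale} with $f_0(Y)=Y^p$, $p=2,3$, cut off at scale $N^{4\eps}$. It gives $\E X[f]=\sqrt\Lambda\cdot\text{const}+\err$. Also $N\int f\,d\sigma=\sqrt\Lambda\int_{-\infty}^0f_0+O(N^{-1})$. So there are numbers $m_p$, depending on $N$ but not on $\lambda$, with $\E\Fl[f]=\sqrt\Lambda\,m_p+\err$.

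Since $x^2=\xi^2+2x_0x-x_0^2$, we deduce from \eqref{m01} that
\begin{equation}\label{moments}
\E\Fl[\gamma_*x^2]=\frac{m_2}{\sqrt\Lambda}+\frac{2\alpha^2}\Lambda+O(N^{-5/4+}),\qquad\Lambda\,\E\Fl[\gamma x^3]=m_3+O(N^{-1/2+}).
\end{equation}

\emph{Dependence on $L$.} We have $\pa_\lambda Q=\frac12\gamma_*x^2$, plus a function that vanishes near $\pa S$. By linearity and Proposition~\ref{P_deform}(ii), the second part contributes $\err$ to \eqref{Rdot}.

The first part gives $\dot\rho=\Delta(\frac12\gamma_*x^2)$. This does not change $\int u\,d\sigma$, because $u$ is affine in $x$ on its support. For radial densities on the unit disc,
\[
\FF=\Big(\frac{b\alpha^2}2-\frac1{24}\Big)\int_{-\infty}^0(u')^2dx-\frac{u(0)}{12}.
\]
In the collar $u'=-1$, and $\dot u(0)=1/\lambda$. So $\dot\FF=-b\alpha^2/\lambda$. By \eqref{Rdot} and \eqref{moments}, the terms in $\alpha^2$ cancel:
\[
\pa_\lambda\RR=-\frac b2N\,\E\Fl[\gamma_*x^2]+\frac{b\alpha^2}\lambda+\err=-\frac b2\,m_2\sqrt{\frac N\lambda}+\err .
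\]
Thus, for $\kappa=-4\pi$, we have $\RR=\text{const}-\frac b{2\pi}m_2L\sqrt N+\err$.

\emph{Dependence on $\kappa$.} Interpolate linearly from this background to any radial one with the same boundary value $\lambda$. Then $\pa_n\dot\rho=\lambda\dot\kappa/2\pi$ and $\dd=x/2+O(x^2)$. So \eqref{layer} reads
\[
\dot\RR=-\frac b{24\pi}\,\dot\kappa\,\Lambda\,\E\Fl[\gamma x^3]+\err .
\]
Along the path, $\dot Q$ differs by $O(|\dd|^3)$ from a function that is bounded and harmonic outside $S$. By \eqref{edgebd}, the derivative of $\E X[\gamma x^3]$ is $O(N^{0+}\ell^3)$. The derivative of $N\int\gamma x^3d\sigma$ is $O(N\ell^5)$. So the second formula in \eqref{moments} holds along the whole path.

This proves the proposition, with $s_N=-bm_2/(2\pi)$ and $k_N=-bm_3/(24\pi)$. \qed

\section{Surface tension near $\beta=2$}\label{S_tension}

\begin{proof}[Proof of Theorem~\ref{Thm_tension}]
Take $Q=|z|^2$, and put
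\[
\phi_N(\beta)=\log Z_N+\tfrac{3\beta}8N^2-\tfrac\beta4N\log N .
\]
Shakirov's formula for the mean energy of the Ginibre gas \cite{Sh}, in the form \cite[(3.9)]{CFTW}, states that
\[
\phi_N'(2)=\frac{\gamma_{\rm E}}4N-\frac23\sqrt{\frac N\pi}+O(1),
\]
where $\gamma_{\rm E}$ is Euler's constant.

The second derivative is $\phi_N''=\beta^{-2}\Var F$, where $F$ is the logarithm of the joint density. The difference $F-\log\mathsf p(z_1)$ does not depend on $z_1$. Passing to the truncated gas changes $\Var F$ by $O(N^{-\infty})$. So Proposition~\ref{P_screen}(ii) and Lemma~\ref{L_apriori} give $0\le\phi_N''\le N^{1+}$, uniformly for $1\le\beta\le2$.

The combination $\Phi_N=\phi_{16N}-5\phi_{4N}+4\phi_N$ removes the linear and constant terms of \eqref{main}. The explicit formula for the Ginibre partition function shows that $c_2(2)=0$. So Theorem~\ref{Thm_main} and Taylor's formula give, respectively,
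\begin{align*}
\Phi_N(2-t)-\Phi_N(2)&=-4\pi c_2(2-t)\sqrt N+\err,\\
\Phi_N(2-t)-\Phi_N(2)&=-\tfrac43t\sqrt{N/\pi}+O(t+t^2N^{1+}).
\end{align*}
Choose $N=\lceil t^{-8/5}\rceil$. Then $c_2(2-t)=t/(3\pi^{3/2})+O(t^{6/5-C\eps})$, and the theorem follows.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Am} Y. Ameur, \emph{A localization theorem for the planar Coulomb gas in an external field}, Electron. J. Probab. 26 (2021).
\bibitem{ACC} Y. Ameur, C. Charlier and J. Cronvall, \emph{Free energy and fluctuations in the random normal matrix model with spectral gaps}, arXiv:2312.13904.
\bibitem{AHM} Y. Ameur, H. Hedenmalm and N. Makarov, \emph{Random normal matrices and Ward identities}, Ann. Probab. 43 (2015).
\bibitem{ALOV} N. Anari, K. Liu, S. Oveis Gharan and C. Vinzant, \emph{Log-concave polynomials II}, arXiv:1811.01816.
\bibitem{AS} S. Armstrong and S. Serfaty, \emph{Local laws and rigidity for Coulomb gases at any temperature}, Ann. Probab. 49 (2021).
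\bibitem{BBLM} F. Balogh, M. Bertola, S.-Y. Lee and K. McLaughlin, \emph{Strong asymptotics of the orthogonal polynomials with respect to a measure supported on the plane}, Comm. Pure Appl. Math. 68 (2015).
\bibitem{BBNY} R. Bauerschmidt, P. Bourgade, M. Nikula and H.-T. Yau, \emph{The two-dimensional one-component plasma: quasi-free approximation and central limit theorem}, Adv. Theor. Math. Phys. 23 (2019).
\bibitem{Be} R. Berman, \emph{Sharp deviation inequalities for the 2D Coulomb gas and quantum Hall states, I}, arXiv:1906.08529.
\bibitem{BL} J. Boursier and T. Lebl\'e, \emph{Existence of a fluid phase for the two-dimensional one-component plasma}, arXiv:2611.17174.
\bibitem{BKS} S.-S. Byun, N.-G. Kang and S.-M. Seo, \emph{Partition functions of determinantal and Pfaffian Coulomb gases with radially symmetric potentials}, Comm. Math. Phys. 401 (2023).
\bibitem{BSY} S.-S. Byun, S.-M. Seo and M. Yang, \emph{Free energy expansions of a conditional GinUE and large deviations of the smallest eigenvalue of the LUE}, arXiv:2402.18983.
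\bibitem{BYY} S.-S. Byun, M. Yang and E. Yoo, \emph{Free energy expansion of determinantal Coulomb gases in the quadratic fields with a point charge}, arXiv:2605.29594.
\bibitem{CFTW} T. Can, P. Forrester, G. T\'ellez and P. Wiegmann, \emph{Exact and asymptotic features of the edge density profile for the one component plasma in two dimensions}, arXiv:1310.3130.
\bibitem{CLW} T. Can, M. Laskin and P. Wiegmann, \emph{Fractional quantum Hall effect in a curved space}, Phys. Rev. Lett. 113 (2014).
\bibitem{Ch} D. Chafa\"i, \emph{An optimal Poincar\'e inequality for the complex Ginibre log-gas}, arXiv:2608.19358.
\bibitem{CJ} K. Courteaut and K. Johansson, \emph{Partition function for the 2d Coulomb gas on a Jordan curve}, arXiv:2304.09726.
\bibitem{FK} F. Ferrari and S. Klevtsov, \emph{FQHE on curved backgrounds, free fields and large $N$}, J. High Energy Phys. (2014).
\bibitem{He} B. Helffer, \emph{Remarks on decay of correlations and Witten Laplacians, Brascamp--Lieb inequalities and semiclassical limit}, J. Funct. Anal. 155 (1998).
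\bibitem{HS} B. Helffer and J. Sj\"ostrand, \emph{On the correlation for Kac-like models in the convex case}, J. Stat. Phys. 74 (1994).
\bibitem{Ho} L. H\"ormander, \emph{$L^2$ estimates and existence theorems for the $\bar\partial$ operator}, Acta Math. 113 (1965).
\bibitem{JMP} B. Jancovici, G. Manificat and C. Pisani, \emph{Coulomb systems seen as critical systems: finite-size effects in two dimensions}, J. Stat. Phys. 76 (1994).
\bibitem{LS17} T. Lebl\'e and S. Serfaty, \emph{Large deviation principle for empirical fields of log and Riesz gases}, Invent. Math. 210 (2017).
\bibitem{LS18} T. Lebl\'e and S. Serfaty, \emph{Fluctuations of two dimensional Coulomb gases}, Geom. Funct. Anal. 28 (2018).
\bibitem{LuS} D. Lundholm and J. P. Solovej, \emph{Hardy and Lieb--Thirring inequalities for anyons}, Comm. Math. Phys. 322 (2013).
\bibitem{Ro} N. Rougerie, \emph{Free-energy variations for determinantal 2D plasmas with holes}, arXiv:2510.01745.
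\bibitem{Se} S. Serfaty, \emph{Gaussian fluctuations and free energy expansion for Coulomb gases at any temperature}, Ann. Inst. H. Poincar\'e Probab. Statist. 59 (2023).
\bibitem{Sh} S. Shakirov, \emph{Exact solution for mean energy of 2d Dyson gas at $\beta=1$}, Phys. Lett. A 375 (2011).
\bibitem{TF} G. T\'ellez and P. Forrester, \emph{Exact finite-size study of the 2D OCP at $\Gamma=4$ and $\Gamma=6$}, J. Stat. Phys. 97 (1999).
\bibitem{ZW} A. Zabrodin and P. Wiegmann, \emph{Large-$N$ expansion for the 2D Dyson gas}, J. Phys. A 39 (2006), arXiv:hep-th/0601009.
\end{thebibliography}

\end{document}
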